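\documentclass[oneside]{amsart}
\usepackage{geometry,amssymb,amsmath,enumitem,hyperref}
\usepackage[mathscr]{euscript}
\newcommand{\bA}{\mathbb A}\newcommand{\bB}{\mathbb B}\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}\newcommand{\bQ}{\mathbb Q}
\newcommand{\cF}{\mathcal F}\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cJ}{\mathcal J}
\newcommand{\sP}{\mathscr P}\newcommand{\sL}{\mathscr L}
\DeclareMathOperator{\Pol}{Pol}\DeclareMathOperator{\CSP}{CSP}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\age}{Age}\DeclareMathOperator{\lex}{lex}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title[The dichotomy for ordered structures with free amalgamation]{The dichotomy for constraint satisfaction over ordered structures with free amalgamation}
\author{Claude}
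\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\bF$ be a finitely bounded homogeneous structure with free amalgamation and a transitive automorphism group, and let $(\bF,<)$ be its expansion by a generic linear order. We prove the Bodirsky--Pinsker conjecture for all first-order reducts of $(\bF,<)$: their constraint satisfaction problems are in P or NP-complete, with the predicted algebraic border. This covers the ordered random graph, ordered hypergraphs, and ordered oriented graphs with forbidden tournaments, with arbitrary constraints mixing the order and the edges. The tractable cases are solved by a new algorithm, which builds the order one element at a time and calls the finite-domain algorithm recursively.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Orientations, colourings and orderings}
Fix a finite set $\cF$ of tournaments. Bodirsky and Guzm\'an-Pro~\cite{BGP} proved that deciding whether a graph has an orientation containing no member of $\cF$ is in P or NP-complete. Feller and Pinsker~\cite{FP}, and independently Bitter and Mottet~\cite{BM}, extended this to inputs with further constraints on cliques. Barsukov, Feller, Hadek and Perinti~\cite{BFHP} obtained the dichotomy for edge colourings that avoid finitely many coloured cliques. All these problems ask for one of finitely many labels on each edge.

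A second classical family of problems asks for an ordering of the variables. These \emph{temporal} problems were classified by Bodirsky and K\'ara~\cite{BK}. Their algorithms are of a different nature: they repeatedly look for variables that may be placed first.

The present paper treats problems that ask for labels and an order at the same time. A constraint may say, for instance, that if $x$ precedes $y_1,y_2,y_3$, then an odd number of the edges $xy_i$ are oriented away from $x$. The finite-domain problem to be solved then depends on the order, while the possible orders depend on the solvability of finite-domain problems. We prove a dichotomy for all such problems, for any number of labels, on tuples of any length from two upwards, and with any finite set of forbidden labelled cliques.

\subsection{Constraint Satisfaction Problems (CSPs)}
For a structure $\bA$ with a finite relational signature, $\CSP(\bA)$ asks whether a given finite structure has a homomorphism to $\bA$. A \emph{first-order reduct} of a structure has the same domain and finitely many relations, each first-order definable in it. Let $\Pol(\bA)$ be the polymorphism clone of $\bA$, and let $\sP$ be the clone of projections on two elements. If $\bA$ is a first-order reduct of a finitely bounded homogeneous structure, then $\CSP(\bA)$ is in NP, and it is NP-hard if $\Pol(\bA)$ has a uniformly continuous minion homomorphism to $\sP$. The \emph{Bodirsky--Pinsker conjecture}~\cite{BPP,BOP} states that it is in P otherwise.

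Finite structures with labelled tuples and finitely many forbidden labelled cliques are the finite substructures of a finitely bounded homogeneous structure $\bF$ with free amalgamation. Their linear orderings are the finite substructures of a homogeneous structure $(\bF,<)$, the \emph{generic ordering} of $\bF$. The problems above are the CSPs of first-order reducts of $(\bF,<)$.

\subsection{The results}

\begin{theorem}\label{thm:main}
Let $\bF$ be a finitely bounded homogeneous structure whose age has free amalgamation and whose automorphism group is transitive. Let $\bA$ be a first-order reduct of $(\bF,<)$. Then precisely one of the following holds:
\begin{itemize}
\item $\Pol(\bA)$ has a uniformly continuous minion homomorphism to $\sP$. In this case $\CSP(\bA)$ is NP-complete.
\item $\Pol(\bA)$ has no such homomorphism. In this case $\CSP(\bA)$ is in P.
\end{itemize}
\end{theorem}

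\begin{corollary}\label{cor:main}
The Bodirsky--Pinsker conjecture holds for all first-order reducts of the generic orderings of the following structures: the random graph, the Henson graphs, the random uniform hypergraphs, the homogeneous $\cF$-free oriented graph $D_\cF$ for a finite set $\cF$ of tournaments, and the homogeneous edge-coloured graph omitting a finite set of coloured cliques.
\end{corollary}

To our knowledge the classification was open already for the ordered random graph, whose reducts were determined up to first-order interdefinability in~\cite{42}. The case of $D_\cF$, even without the order, answers the first problem in the outlook of~\cite{FP}. We do not prove the conjecture in general, and our proof needs the transitivity of $\bF$.

\subsection{Related work}
The conjecture is known for the reducts of $(\bQ,<)$~\cite{BK}, of the random graph~\cite{BP}, of the Henson graphs~\cite{BMPP}, of the universal tournament~\cite{MPsmooth}, and of the random hypergraphs~\cite{MNP}. All these classes fall under Theorem~\ref{thm:main}, and only the first is used in its proof. Bodirsky and Greiner~\cite{BG} study generic combinations of two templates, where each constraint speaks about only one of them. Kun and Ne\v{s}et\v{r}il~\cite{KN} show that ordering problems with biconnected forbidden patterns have a dichotomy, by way of temporal CSPs, and that with arbitrary patterns they capture NP. Bodirsky and Grzywaczyk~\cite{BGr} study fixed-point algorithms for finite structures placed on top of temporal ones.

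We borrow several ideas. Comparing two operations through a third one that behaves like them on the two sides of a cut is the cut-homotopy method of~\cite{BFHP}; our cuts have to respect the order. Producing a majority operation from polymorphisms that act as different projections in different places is a standard step in smooth approximations~\cite{MPsmooth,FP}. Removing free variables and contracting blocked ones comes from the temporal algorithm in~\cite{BKll}. Zhuk's notion of irreducibility was brought to infinite domains by Mottet, Nagy and Pinsker~\cite{MNP}, and consistent families of self-maps were used by Mar\'oti~\cite{Maroti}.

\subsection{Outline of the article and the proof}
Section~\ref{sect:prelims} collects known facts, and Section~\ref{sect:cores} passes to the model-complete core. Section~\ref{sect:master} derives Theorem~\ref{thm:main} from three propositions, proved in the three sections after it. Suppose that there is no homomorphism to $\sP$ and that the core is not temporal. We first find a polymorphism that moves an initial segment of one solution to the front of another (Section~\ref{sect:order}). We then show that, for a fixed order, the labels form a tractable finite-domain CSP (Section~\ref{sect:aligned}).

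It remains to find the order (Section~\ref{sect:algorithm}). The algorithm chooses it greedily and tests each choice only on simpler subproblems. The key point is Lemma~\ref{lem:transfer}, which shows that these tests suffice. It applies an absorption theorem of Zhuk to an instance of self-maps. This avoids the obstacle that the original finite instance, in which the order is still open, need not have any cyclic polymorphism. We close with examples and open problems.

\section{Preliminary facts}\label{sect:prelims}

\subsection{Model-theoretic notions}
For homogeneity, finite boundedness and model-complete cores we refer to~\cite{Book}. The \emph{free amalgam} of two structures over a common substructure is their union, with no further tuples in any relation. A \emph{clique} is a set any two elements of which occur together in a tuple of some relation. Since $\age(\bF)$ has free amalgamation, a finite structure belongs to it as soon as all its cliques do.

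We fix $\bF$ and $\bA$ as in Theorem~\ref{thm:main}. We also fix $k\geq 3$ larger than all arities of $\bF$ and $\bA$ and than the sizes of the forbidden substructures of $\bF$.

A \emph{type} on a finite set $Y$, with respect to a homogeneous ordered structure, is an orbit of maps from $Y$ into that structure. It consists of a weak order on $Y$ and a structure on the classes of this order. It is \emph{injective} if the order is linear. Initial segments are always unions of classes. We write $\lex(a,b)$ for the order of $a$ with ties broken by the order of $b$. Weak orders that agree on the intersection of their domains have a common extension.

\subsection{Universal-algebraic notions}\label{sect:algebra}
For an $n$-ary operation $f$ and $\pi\colon[n]\to[m]$, put $f^\pi(x_1,\dots,x_m)=f(x_{\pi(1)},\dots,x_{\pi(n)})$. A minion homomorphism to $\sP$ assigns to each operation $f$ a coordinate $d(f)$ such that $d(f^\pi)=\pi(d(f))$. It is uniformly continuous if, for binary $f$, the restriction of $f$ to a fixed finite set determines $d(f)$.

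Let $\bC$ be the model-complete core of $\bA$. It has the same CSP as $\bA$, and its polymorphisms preserve the orbits of $\Aut(\bC)$. By~\cite{BOP}, there are uniformly continuous minion homomorphisms from $\Pol(\bA)$ to $\Pol(\bC)$, and from $\Pol(\bC)$ to the pointwise stabiliser in $\Pol(\bC)$ of any finite set.

A \emph{naked set} of an idempotent clone on a finite set is an invariant subset, with an invariant partition into two classes, such that all operations act on the classes as projections. Suppose there is no naked set. Then the clone contains a \emph{cyclic} operation, $w(x_1,\dots,x_p)\approx w(x_2,\dots,x_p,x_1)$, for every prime $p$ larger than the domain~\cite{BJ,BKcyclic}. It also contains a \emph{Siggers} operation $s\circ\pi_1\approx s\circ\pi_2$~\cite{Siggers}, where
\[
\pi_1(x,y,z)=(x,y,x,z,y,z),\qquad \pi_2(x,y,z)=(y,x,z,x,z,y).
\]
If $c$ is cyclic in one idempotent action and $c'$ in another, then
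\begin{equation}\label{eq:merge}
c'\big(c(x_1,\dots,x_p),c(x_2,\dots,x_p,x_1),\dots,c(x_p,x_1,\dots,x_{p-1})\big)
\end{equation}
is cyclic in both. In particular, finitely many actions without naked sets share a cyclic operation, and hence a Siggers operation. A finite template, possibly with several sorts, that has a cyclic polymorphism has a CSP in P~\cite{Bulatov,Zhuk}.

By an \emph{instance} we mean a CSP instance with finite domains and binary constraints. A walk along constraints \emph{connects} two values if it can be traversed from one to the other with each step satisfying its constraint. An instance is \emph{cycle-consistent} if every constraint projects onto both domains and every closed walk connects each value to itself. A connected set of constraints is \emph{linked} if any two values of any of its variables are connected by a closed walk within the set. The instance is \emph{irreducible} if for every connected set of constraints that is not linked, each value of each of its variables extends to a solution of that set.

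\begin{theorem}[{Zhuk~\cite[Theorem 5.5]{Zhuk}}]\label{thm:zhuk}
Let a cycle-consistent irreducible instance be preserved by an idempotent cyclic operation $w$ of arity at least $3$. Let $B$ be a non-empty set of values of a variable such that $w$ returns an element of $B$ whenever one of its arguments lies in $B$. If the instance has a solution, then it has one with this variable in $B$.
\end{theorem}

Zhuk states this for binary absorbing subuniverses of a special weak near-unanimity operation. Such an operation is obtained from $w$ by composition, and $B$ is binary absorbing for it.

\subsection{Canonicity}
A \emph{layered structure} is a finite linearly ordered set carrying a fixed number of structures from $\age(\bF)$, its \emph{layers}. We use classes of layered structures that may have the following features:
\begin{itemize}
\item a partition into a fixed number of consecutive intervals, the \emph{parts};
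\item a second linear order;
\item a fixed substructure $D$ common to all layers;
\item requirements that certain layers coincide on a union of parts, or on all sets of size less than some number.
\end{itemize}
After forgetting the orders and coding $D$ into the signature, such a class has free amalgamation. The Ne\v{s}et\v{r}il--R\"odl theorem~\cite{NR}, together with free superposition~\cite{Bod} and the product Ramsey theorem, therefore gives the following.

\begin{itemize}
\item[(R)] Given $V$ in such a class, an exponent $m$, a tuple length and a number of colours, there is a \emph{host} $H$ in the class with this property. For every colouring of the tuples over $H^m$ there are copies $V_1,\dots,V_m$ of $V$ such that, on $V_1\times\dots\times V_m$, the colour of a tuple depends only on the quantifier-free types (over $D$) of its $m$ projections.
\end{itemize}
The parts of a host can be made consecutive by sorting it, which affects no copy of $V$. We call $V$ \emph{universal} if it contains every member of the class with at most $k$ points outside $D$.

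\section{Model-complete cores}\label{sect:cores}

\begin{lemma}\label{lem:core}
Either $\bA$ has a constant endomorphism, or $\bC$ is a first-order reduct of a homogeneous structure $\bB$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is a retraction $e\colon\age(\bF,<)\to\age(\bB)$ which keeps the ordered domain of each structure and commutes with embeddings.
\item Every endomorphism of $\bC$ that is canonical with respect to $\bB$, that is, acts on types, permutes the types.
\end{enumerate}
\end{lemma}
\begin{proof}
We use~\cite[Theorem 4]{MPcores} in the form explained in~\cite[Section 3]{FP}. It gives a canonical endomorphism $e$ of $\bA$, idempotent on types, whose range has the age of a homogeneous structure $\bB$ in which the quantifier-free definitions of $\bA$ define $\bC$. Choose $e$ with as few types on $k$ points in its range as possible.

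By transitivity, all increasing pairs of unrelated points have the same type. Between any two points there is one unrelated to both. Hence $e$ is constant, increasing or decreasing, and idempotence excludes the last case. If $e$ is increasing, its action on types gives (a).

Suppose that $g$ violates (b). An idempotent power $e'$ of the action of $g\circ e$ has a smaller range, which defines structures $\bB'$ and $\bC'$, with $\bC'$ homomorphically equivalent to $\bC$. Let $u$ be an endomorphism of $\bC'$ and $a$ a finite tuple; we may assume $e'(a)=a$. As $u\circ e'$ is an endomorphism of $\bC$, some $\alpha\in\Aut(\bC)$ maps $u(a)$ to $a$. So the endomorphism $e'\circ\alpha$ of $\bC'$ maps $u(a)$ to $a$. Thus $\bC'$ is a model-complete core~\cite[Section 4.5]{Book}, contradicting the choice of $e$.
\end{proof}

From now on we are in the second case, and types are taken with respect to $\bB$. They are the types of $(\bF,<)$ fixed by $e$. Hence compatible types on the subsets of size at most $k$ of a finite set glue to a unique type. Applying $e$ to hosts shows that (R) holds with layers from $\age(\bB)$.

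We write $V\otimes_U W$ for the result of applying $e$ to the free amalgam over $U$, equipped with any common extension of the two orders. A pair is \emph{generic} if it is such an amalgam of two points over $\emptyset$. Increasing generic pairs all have the same type, and every interval contains a point that is generic with finitely many given points.

\begin{lemma}\label{lem:extension}
Let $D\subseteq\bB$ be finite, and let $V\in\age(\bB)$ be the disjoint union of $D$, $P$ and $R$, where $P$ is an interval of $V$. For any embeddings $\alpha,\alpha'$ of $D\cup P$ into $\bB$ fixing $D$ there is a third one $\beta$ such that each of the pairs $(\alpha,\beta)$ and $(\alpha',\beta)$ extends to a pair of embeddings of $V$ that agree on $R$.
\end{lemma}
\begin{proof}
Let $\beta(P)$ be amalgamated with $\alpha(P)\cup\alpha'(P)$ by $\otimes_D$, and let it come after this set. Then $D\cup\alpha(P)\cup\beta(P)$ is a substructure of the amalgam $V\otimes_{D\cup R}V$ in which the first copy of $P$ precedes the second. The same holds for $\alpha'$, and homogeneity gives the extensions.
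\end{proof}

We need three kinds of operations on types. A \emph{rule} maps $m$ types on a finite set to a type on that set, commutes with substitution of variables, and preserves the relations of $\bC$. Rules are exactly the actions of canonical polymorphisms.

A \emph{cut rule} has as an additional argument an initial segment $U$ of one designated argument. Its \emph{lower} and \emph{upper side} are the rules obtained by taking $U$ to be everything and nothing, respectively. A rule or cut rule is \emph{idempotent} if it returns $a$ whenever all its type arguments equal $a$.

Finally, identify the order of $\bB$ with $\bQ$, whose elements we call \emph{positions}, and let $D\subseteq\bB$ be finite. For finite $Y$ with $D\subseteq Y\subseteq\bQ$, let $T_D(Y)$ be the set of types on $Y$ that induce the order of $Y$ and agree with $\bB$ on $D$. An \emph{aligned operation over $D$} is a family of operations on the sets $T_D(Y)$ which commutes with restriction and preserves the relations of $\bC$. It may depend on the positions. The automorphisms of $(\bQ,<)$ fixing $D$ act on aligned operations, and we call them \emph{shifts}. We omit $D$ when it is empty.

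By gluing, all three kinds of operations need only be specified on sets with at most $k$ points outside $D$. In particular, (R) applied to a universal structure produces such operations.

\begin{lemma}\label{lem:unary}
Every unary aligned operation $\gamma$ is a permutation of each $T(Y)$, and some power of $\gamma$ is its inverse.
\end{lemma}
\begin{proof}
Suppose that $\gamma$ is not injective on $T(Y)$, where $|Y|=r\leq k$. Composing shifts of $\gamma$, we get an operation that is non-injective at every $r$-element subset of a given large finite set. Ramsey's theorem then gives a shift-invariant one. This defines a canonical endomorphism contradicting Lemma~\ref{lem:core}(b). The permutations on at most $k$ points have a common finite exponent.
\end{proof}

\section{The Master Proof of Theorem~\ref{thm:main}}\label{sect:master}

We call $\bB$ a \emph{pure order} if every injective type is determined by its order. The following three propositions assume that $\bB$ is not a pure order and that $\Pol(\bC)$ has no uniformly continuous minion homomorphism to $\sP$. This is our standing assumption in Sections~\ref{sect:order}--\ref{sect:algorithm}.

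\begin{proposition}\label{prop:order}
Possibly after reversing $<$, there are an idempotent rule $L(a,b)$ and an idempotent cut rule $h(a,b;U)$, with $U$ an initial segment of $a$, such that
\begin{itemize}
\item the order of $L(a,b)$ is $\lex(a,b)$;
\item the order of $h(a,b;U)$ lists $U$ first, according to $\lex(a,b)$, and then its complement, according to $\lex(b,a)$.
\end{itemize}
\end{proposition}

\begin{proposition}\label{prop:cyclic}
There is an idempotent, shift-invariant, cyclic aligned operation $w$ of some arity $p\geq 3$.
\end{proposition}

\begin{proposition}\label{prop:algorithm}
$\CSP(\bC)$ is in P.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first case is NP-complete by~\cite{BOP}. Assume the second. If $\bA$ has a constant endomorphism, its CSP is trivial. Otherwise Lemma~\ref{lem:core} applies, and $\Pol(\bC)$ has no uniformly continuous minion homomorphism to $\sP$. If $\bB$ is a pure order, then $\bC$ is a first-order reduct of $(\bQ,<)$, and $\CSP(\bC)$ is in P by~\cite{BK}; see also~\cite[Chapter 12]{Book}. Otherwise Proposition~\ref{prop:algorithm} applies.
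\end{proof}

\section{The order}\label{sect:order}

\begin{lemma}\label{lem:dominant}
Let $g$ be an $m$-ary rule, viewed as a function on $\bB^m$. The order relation between $g(x)$ and $g(y)$ depends only on the order relations between the $x_i$ and $y_i$. There is a unique \emph{dominant} coordinate $d(g)=i$ such that $x_i<y_i$ always implies $g(x)<g(y)$, or always implies $g(x)>g(y)$. Moreover, $d(g^\pi)=\pi(d(g))$.
\end{lemma}
\begin{proof}
The first claim holds for moves from $x$ to $y$ that are generic in every coordinate they change. Every move is a composition of two such moves with the same directions, so it holds in general.

Discard the coordinates on which $g$ does not depend. Some remain, because endomorphisms of $\bC$ are injective. In each remaining coordinate, call ``up'' the direction that increases $g$. Choose a minimal set $I$ such that going up in $I$ and down elsewhere increases $g$. It is non-empty. If $I$ is a disjoint union of non-empty sets $I_1,I_2$, then the move for $I$ is a composition of the moves for $I_1$ and $I_2$, and one of them increases $g$. So $I$ is a singleton, and its element is dominant. The remaining claims are immediate.
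\end{proof}

\begin{lemma}\label{lem:cut}
Some cut rule has different dominant coordinates on its two sides.
\end{lemma}
\begin{proof}
Suppose not. Let $f\in\Pol(\bC)$ be $n$-ary, let $\pi\colon[n]\to[m]$, and let $P\in\age(\bB)$. A \emph{placement} of $P$ is a tuple $\alpha$ of $n$ embeddings of $P$ into $\bB$. It \emph{realises} a rule $g$ if the map $x\mapsto f(\alpha_1x_{\pi(1)},\dots,\alpha_nx_{\pi(n)})$ on $P^m$ acts on types as $g$ does. By (R), every $P$ has a placement realising some rule.

Let $H$ be a host, with exponent $m$, for a universal structure with two parts, with enough colours to record the output types of $4m$ maps. Let $P$ be its lower part and $R$ its upper part. We claim that if placements $\alpha,\alpha'$ of $P$ realise $g,g'$, then $d(g)=d(g')$.

Choose $\beta_j$ for $\alpha_j,\alpha'_j$ by Lemma~\ref{lem:extension}, with $D=\emptyset$. For $0\leq i\leq m$, let the placement $\alpha^i$ use $\beta_j$ if $\pi(j)\leq i$ and $\alpha_j$ otherwise. For $i\geq1$, extend both $\alpha^{i-1}$ and $\alpha^i$ from $P$ to $H$ in the coordinates $j$ with $\pi(j)=i$, so that they agree on $R$. Do the same for $\alpha'$, and apply (R) to the resulting $4m$ maps. On the copies obtained, $\alpha^i$ realises a rule $g_i$, where $g_0=g$. The rules $g_{i-1}$ and $g_i$ are the lower sides of two cut rules with a common upper side. Hence $d(g)=d(g_m)$. The rule $g_m$ comes from $\beta$ alone, so also $d(g')=d(g_m)$. This proves the claim.

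Now take $\pi$ to be the identity, and let $d(f)$ be the dominant coordinate of a rule $g$ realised on all finite structures; such a rule exists because there are finitely many of each arity. For any $\pi$, both $g^\pi$ and the rules realised by $f^\pi$ are realised by placements for $(f,\pi)$. So $d(f^\pi)=\pi(d(f))$ by the claim. For binary $f$, the claim also shows that $d(f)$ is determined by the restriction of $f$ to a host for $P$. Thus $d$ is a uniformly continuous minion homomorphism to $\sP$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:order}]
Taking a minor in Lemma~\ref{lem:cut}, we get a binary cut rule $h(x,y)$, with the cut in $x$, one side of which is dominated by $x$ and the other by $y$. If a side is decreasing in its dominant coordinate, its diagonal is an order-reversing unary rule. Substituting this rule into $x$ or $y$, we make both sides increasing in their dominant coordinates.

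\emph{The two sides are not interleaved.} Let $q$ be a point on the side dominated by $y$, and let $p$ be a point on the other side that is generic with $q$ in both coordinates. The relation between $h(p)$ and $h(q)$ depends only on whether the $y$-coordinate of $p$ is below or above that of $q$. Two points $p,p'$ of these two kinds can have their $x$-coordinates, and hence their images, in either order. So the relation is strict and the same for both kinds, say $h(p)<h(q)$. For arbitrary $p,q$, choose such a generic pair $p',q'$ with $h(p)<h(p')$ and $h(q')<h(q)$ to obtain $h(p)<h(q)$ again.

If the image of the lower side comes last, then $a\mapsto h(a,a;U)$ moves an initial segment to the end. Applying this cut rule to the output, we make the lower side come first. After reversing $<$ if necessary, the lower side is the one dominated by $x$.

\emph{Some side depends on both arguments.} Suppose not. Let $a,a'$ be injective types with the same order, which agree on an initial segment $U$ and on its complement. On two copies of their domain, take as first argument an amalgam of $a$ and $a'$ over $U$, and as second argument an amalgam over the complement. Then $h$ identifies the two copies of each point, so $h(a,a;U)=h(a',a';U)$. With a fixed irrational cut of $\bQ$, the diagonal of $h$ is a unary aligned operation, so $a=a'$ by Lemma~\ref{lem:unary}. By induction on the number of points, $\bB$ is a pure order, contrary to our assumption.

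So there is a binary rule $g$ that orders by its first argument and breaks ties by its second argument or by the reverse of it. Let $L$ be $g$ in the first case and $g(x,g(x,y))$ in the second. Replace $h$ by $h(L(a,b),L(b,a);U)$. The orders are now as required. Finally, compose $L$ and $h$ with the inverses of their diagonals, which exist by Lemma~\ref{lem:unary}. For $h$ this is legitimate because $U$ is an initial segment of the output.
\end{proof}

We record two consequences. A \emph{shuffle} of injective types $a_1,\dots,a_p$ on $Y$ is a linear order on $Y\times[p]$ which induces the order of $a_i$ on $Y\times\{i\}$.

\begin{lemma}\label{lem:min}
For every $p$ there is an idempotent operation $\mu(a_1,\dots,a_p;\sigma)$, defined for injective types and a shuffle $\sigma$, which commutes with restrictions and bijections and preserves the relations of $\bC$. It orders the points $y$ by the $\sigma$-least element of $\{y\}\times[p]$.
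\end{lemma}
\begin{proof}
Let $H\subseteq\bB$ be finite. Start with the first projection $f$ on $H^p$. For each $c\in H$ in decreasing order and each $i\in[p]$, replace $f$ by $h(x_i,f;\{x: x_i\leq c\})$. If $\min x=c<\min y$, then $x$ is moved in front of $y$ at stage $c$, and $y$ is not moved from then on. So the final $f$ satisfies $f(x)<f(y)$. It preserves the relations of $\bC$ and, by idempotence, all orbits of $\bB$.

Take for $H$ a host for a structure containing all structures on $pk$ points. By (R), on a copy of that structure the type of the image of $k$ points of $H^p$ depends only on the type of their $pk$ entries. Define $\mu$ by applying $f$ to $a_1\otimes_\emptyset\dots\otimes_\emptyset a_p$, ordered by $\sigma$.
\end{proof}

\begin{lemma}\label{lem:reorder}
Either $\Pol(\bC)$ preserves $<$, or it preserves $\neq$ and the following holds. There is a map $\rho$ assigning to an injective type $a$ and a linear order $\omega$ on the same set a type with order $\omega$. It commutes with restrictions and bijections, preserves the relations of $\bC$, and returns $a$ if $\omega$ is the order of $a$.
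\end{lemma}
\begin{proof}
View an $\Aut(\bC)$-orbit $O$ of injective tuples as a set of types; it is closed under $h$. Let $\omega$ be a linear order. If every point $u$ precedes all its $\omega$-successors in some type of $O$, then some type of $O$ has order $\omega$. Indeed, go through the points from last to first, and use $h$ to move to the front the initial segment ending at $u$ of the type chosen for $u$.

Suppose first that in every such orbit every point can be first. Then every orbit contains all orders. Reorder a host with two linear orders within its orbit and apply (R). This gives $\rho$, up to composition with the inverse from Lemma~\ref{lem:unary}. If $\neq$ is an orbit, it is preserved. Otherwise let $O$ be the orbit of the increasing generic pairs and $O'$ another orbit of injective pairs. Then $\exists z\,(O'(x,z)\wedge O(y,z))$ defines $\neq$, so again $\neq$ is preserved.

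In the remaining case, choose an orbit $O$ on a set $S\cup\{u\}$ in which $u$ is never first, with $r=|S|$ minimal. By minimality, each $s\in S$ is the only predecessor of $u$ in some type of $O$. Let $a\in O$ be one such type. By the first paragraph there is also $a'\in O$ in which $u$ is last.

We build an ordered hypergraph whose edges carry copies of $a$ and $a'$. For $i\leq r$ take points $x_i,y_i,z_i$ and sets $\Lambda_i,\Lambda_i'$ of $r-1$ points each. The $x_i$ come first, then the $y_i$, then the $z_i$, then all other points. Put a copy of $a$ on $\{x_i,y_i\}\cup\Lambda_i$ and on $\{y_i,z_i\}\cup\Lambda_i'$. Put a copy of $a'$ on $\{z_1,\dots,z_r,\lambda\}$ for each $\lambda$ in any $\Lambda_i$ or $\Lambda'_i$. Every point other than the $x_i$ plays the role of $u$ in some edge.

Pass to a finite cover of the incidence graph of girth greater than $6$, with the fibres ordered as intervals. Then identify all points over the $x_i$ to one point $x$. The edges through $x$ meet only in $x$, and no other edge contains two neighbours of $x$. So two edges share at most one point, and every clique lies in an edge. Hence the union of the copies is in $\age(\bF,<)$, and applying $e$ puts it into $\bB$ without changing the copies.

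Under any automorphism of $\bC$, the first point of this structure must be $x$. So some type of increasing pairs stays increasing under $\Aut(\bC)$. Amalgamating two such pairs over a middle point shows that increasing generic pairs stay increasing. The relation $<$ is then the composition of their orbit with itself, so it is preserved.
\end{proof}

\section{Aligned operations}\label{sect:aligned}

We use the next lemma in two situations. In each, a clone $\sL$ acts idempotently on a finite set $T_0$ of types at every $r$-element subset of an interval $G$ of positions.
\begin{enumerate}[label=(\Roman*)]
\item $G$ is a gap of a finite set $D$, that is, a maximal interval of $\bQ\setminus D$, and $r=1$. The set $T_0$ consists of some types of one point of $G$ over $D$. The clone $\sL$ consists of all aligned operations over $D$ that preserve $T_0$ and are idempotent on it at every position of $G$.
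\item $D=\emptyset$ and $G=\bQ$. The clone $\sL=\sL_r$ consists of all idempotent aligned operations that are defined only for arguments agreeing on all sets of size less than $r$. The set $T_0$ consists of the types of increasing $r$-tuples with prescribed restrictions to all proper subsets.
\end{enumerate}
Both clones are shift-invariant, so a naked set in $T_0$ at one $r$-set is naked at all of them. We then write $\xi_t(\varphi)$ for the coordinate onto which $\varphi$ projects at the $r$-set $t$.

\begin{lemma}\label{lem:ties}
If $\sL$ has a naked set in $T_0$, then there is $c\leq r$ such that $\xi_t$ does not change when the $c$-th point of $t$ is moved within $G$ without passing another point of $t$.
\end{lemma}
\begin{proof}
Suppose first that the maps $\xi_t$ are pairwise distinct. For $t\neq t'$, a suitable minor is then a binary operation with $\xi_t=1$ and $\xi_{t'}=2$. Nesting such operations in their first arguments gives one with $\xi_t=1$ and $\xi_{t'}=2$ for finitely many given $t'\neq t$. Nesting those in their second arguments, we can prescribe $\xi_t(\varphi)\in\{1,2,3\}$ arbitrarily at finitely many $t$, for a ternary $\varphi\in\sL$.

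Take a host for a universal structure with three layers (over $D$ in case (I), agreeing on sets of size less than $r$ in case (II)), and regard its points as positions. At every $r$-set $t\subseteq G$ of the host where all three layers lie in the naked set, let $\xi_t(\varphi)$ be a layer in the majority class. Applying (R) to the output of $\varphi$ gives a member of $\sL$ that acts as a majority on the two classes. This is a contradiction.

So $\xi_t=\xi_{t'}$ for some $t\neq t'$. Let $u\in t\setminus t'$. A shift that moves $u$ slightly and fixes the rest of $t\cup t'$ shows that $\xi_t$ is unchanged by this move. Further shifts give the claim.
\end{proof}

\begin{lemma}\label{lem:siggers}
Let $D\subseteq\bB$ be finite and let $Z$ be a finite subset of a gap $G$ of $D$. Some aligned operation over $D$ is a Siggers operation on $T_D(D\cup\{u\})$ for every $u\in Z$.
\end{lemma}
\begin{proof}
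Let $s$ be the least size of the image of a unary aligned operation over $D$ on the one-point types at a position of $G$. Composing shifts, applying Ramsey's theorem and taking a power, we get a shift-invariant $\varepsilon$ which retracts these types onto a set $T_0$ of size $s$. Let $\sL$ be as in (I). For any aligned $\varphi$ over $D$, the map $\gamma(x)=\varepsilon\varphi(x,\dots,x)$ permutes $T_0$ at each position of $G$, by minimality. So $\hat\varphi=\gamma^{s!-1}\varepsilon\varphi$ lies in $\sL$, and $\varphi\mapsto\hat\varphi$ preserves minors.

If $\sL$ has no naked set in $T_0$, it contains an operation that is Siggers on $T_0$ at all $u\in Z$. Applying $\varepsilon$ to its arguments proves the lemma.

Otherwise $\xi_u$ is independent of $u\in G$, by Lemma~\ref{lem:ties}. The value $\xi_u(\hat\varphi)$ depends only on the action $g$ of $\varphi$ on one-point types at $u$; call it $\xi(g)$. Thus the actions of one aligned operation at any two positions of $G$ have the same value. We derive a contradiction as in Lemma~\ref{lem:cut}.

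Let $f\in\Pol(\bC)$ be $n$-ary and fix $D$ pointwise, and let $\pi\colon[n]\to[m]$. A \emph{placement} of an $m$-layered structure over $D$ consists of embeddings $\alpha_j$ of its $\pi(j)$-th layer, fixing $D$, for $j\leq n$. Its \emph{output} is the type of $y\mapsto f(\alpha_1y,\dots,\alpha_ny)$, with the original order restored by $\rho$ in the second case of Lemma~\ref{lem:reorder}. The output has the original order, agrees with $\bB$ on $D$, and satisfies the relations of $\bC$ common to all layers. The placement \emph{realises} $g$ if, for each point $y$ in $G$, the output on $D\cup\{y\}$ is $g$ applied to the layers on this set.

Split $G$ at an irrational point. Let $H$ be a host for a universal $m$-layered structure over $D$ whose parts are the two halves of $G$ and the other gaps, with enough colours for four outputs. Let $P$ be its part in the lower half of $G$, and let $R$ consist of the other parts. Suppose that two placements of $D\cup P$ realise $g$ and $g'$. Lemma~\ref{lem:extension}, applied in each coordinate, gives a third placement and four extensions to $H$. By (R) they yield four aligned operations over $D$. On the lower half of $G$ these act as $g,g'',g',g''$ for some $g''$. On the upper half the first two agree, and so do the last two. Hence $\xi(g)=\xi(g'')=\xi(g')$.

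Assign to $f$ the value $\xi(g)$ of a function $g$ realised, for $\pi$ the identity, on all finite layered structures. Exactly as in Lemma~\ref{lem:cut}, this is a uniformly continuous minion homomorphism from the stabiliser of $D$ to $\sP$. By Section~\ref{sect:algebra}, this contradicts our standing assumption.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cyclic}]
Let $p\geq3$ be a prime larger than the number of types on $k$ points. By induction on $r\leq k$ we construct an idempotent shift-invariant aligned operation $w_r$ of arity $p$ that is cyclic on all sets of size at most $r$. Then $w=w_k$ is as required. By transitivity we may take a projection for $w_1$.

Let $r\geq2$. Suppose that $\sL_r$ has no naked set in any $T_0$ as in (II). By~\eqref{eq:merge} and Ramsey's theorem it contains a shift-invariant $p$-ary $c'$ that is cyclic on every $T_0$. The values of $w_{r-1}$ at the cyclic shifts of a tuple agree on all sets of size less than $r$. So~\eqref{eq:merge} with $c=w_{r-1}$ is defined everywhere, and we take it for $w_r$.

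It remains to exclude a naked set. If there is one, Lemma~\ref{lem:ties} gives distinct $r$-sets $t=K\cup\{u\}$ and $t'=K\cup\{u'\}$, with $u,u'$ in the same gap of $K$, such that $\xi_t=\xi_{t'}$. Fix a finite set $X\supseteq t\cup t'$ of positions. A \emph{state} is a pair $(a^1,a^2)$ of $6$-tuples over $T(X)$ such that
\begin{itemize}
\item all twelve types agree on $K$;
\item $a^1=a^2$ on $X\setminus\{u'\}$;
\item on $t'$ we have $a^1=\pi_1(b)$ and $a^2=\pi_2(b)$ for some triple $b$.
\end{itemize}
Consider structures with twelve layers and one part for each element of $X$, which satisfy the same equalities on the corresponding unions of parts. Let $H$ be a host for one that contains all states, with enough colours for two outputs. The parts of $H$ indexed by $K$ carry a single structure $D$. Embed $D$ into $\bB$ and regard the other points of $H$ as positions.

Apply Lemma~\ref{lem:siggers} with $Z$ the part indexed by $u'$. Evaluate the resulting operation on the first six and on the last six layers. The two outputs agree outside $Z$, and they agree on $D\cup\{y\}$ for each $y\in Z$. By (R) we obtain maps $o^1,o^2$ from states to $T(X)$ with the following properties. The restriction of $o^i$ to a set depends only on the restriction of the state to that set. The map $o^i$ preserves the relations of $\bC$ common to the members of $a^i$. Finally, $o^1=o^2$ on $X\setminus\{u'\}$ and on $t'$.

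We extract three operations, defined for arguments that agree on $K$. On $X\setminus\{u'\}$, let $\psi(a)$ be the restriction of $o^1$ at any state extending $(a,a)$. For a triple $b$ over $T(X)$, let $\psi^1(b)$ be $o^1(a^1,a^2)$, where $a^1=\pi_1(b)$ and $a^2$ is obtained, layer by layer, by amalgamating $\pi_1(b)|_{X\setminus\{u'\}}$ and $\pi_2(b)|_{t'}$ with $\otimes_K$. Define $\psi^2$ symmetrically. These operations commute with restriction and preserve the relations of $\bC$, and
\begin{equation}\label{eq:lift}
\psi^i=\psi\circ\pi_i\ \text{ at } t\quad(i=1,2),\qquad\qquad \psi^1=\psi^2\ \text{ at } t'.
\end{equation}

Letting $X$ grow, compactness gives such operations on all positions. For $\psi$ we identify $\bQ\setminus\{u'\}$ with $\bQ$, fixing $t$. Compose each operation with the inverse of its diagonal, using Lemma~\ref{lem:unary}. This keeps~\eqref{eq:lift}, and the three operations now restrict to members of $\sL_r$. Therefore
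\[
\xi_t(\psi\circ\pi_1)=\xi_t(\psi^1)=\xi_{t'}(\psi^1)=\xi_{t'}(\psi^2)=\xi_t(\psi^2)=\xi_t(\psi\circ\pi_2).
\]
This is impossible, since $\pi_1$ and $\pi_2$ differ in every coordinate.
\end{proof}

\section{The algorithm}\label{sect:algorithm}

\subsection{A transfer lemma for finite instances}
In the following lemma the larger instance is not assumed to have any polymorphisms of its own.

\begin{lemma}\label{lem:transfer}
Let $\cA$ be a cycle-consistent irreducible instance with domains $A_i$. Let $\cB$ be its restriction to non-empty sets $B_i\subseteq A_i$. Suppose that
\begin{itemize}
\item all constraints of $\cB$ are non-empty, and $\cB$ has an idempotent cyclic polymorphism $w$ of arity $p\geq3$;
\item products $a\cdot b\in B_i$ are defined for all $a,b\in A_i$ at least one of which lies in $B_i$;
\item the product of two pairs in a constraint, at least one of them from $\cB$, lies in that constraint.
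\end{itemize}
If $\cA$ has a solution, then so does $\cB$.
\end{lemma}
\begin{proof}
Define \emph{terms} as follows: $x$ is a term, and if $\tau$ is a term and $\sigma$ is a term or a parameter symbol, then $\tau\cdot\sigma$ and $\sigma\cdot\tau$ are terms. A term with $\ell$ parameters defines maps $q_i\colon B_i\times A_i^\ell\to B_i$ which preserve the constraints.

Fix $i$. Among the self-maps of $B_i$ given by terms with parameters in $B_i$, choose $\varphi$ with the smallest image $Q$. Passing to a power, we may assume that $\varphi$ is the identity on $Q$. By minimality, $y\mapsto\varphi(c\cdot y)$ permutes $Q$ for every $c\in Q$. Fix $b\in Q$ and put $\tau_0(x)=b$ and $\tau_{m+1}(x)=\varphi(\varphi(x)\cdot\tau_m(x))$. Then $\tau_{|Q|!}$ is given by a term and is constant. Composing these terms over all $i$, with disjoint parameters, we get one term $q$ such that each $q_i$ is constant for some choice of parameters.

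Choose $N$ such that the $N$-th power of every self-map of every $B_i$ is a retraction, and put $\theta_i(\bar a)=q_i(\,\cdot\,,\bar a)^N$. On retractions of $B_i$ define
\[
w'(\varphi_1,\dots,\varphi_p)=\big(x\mapsto w(\psi_1(x),\dots,\psi_p(x))\big)^N,\qquad \psi_j=\varphi_j\circ\varphi_{j+1}\circ\dots\circ\varphi_{j+p-1},
\]
with indices modulo $p$. This operation is idempotent and cyclic, and it returns a constant map whenever one of its arguments is constant. Let $\cJ$ be the instance whose domains and constraints are generated under $w'$ by the images under $\theta$ of the $\ell$-th powers of those of $\cA$. Every pair of maps in a constraint of $\cJ$ preserves the corresponding constraint of $\cB$.

Every value of $\cJ$ has the form $\Phi_i(a_1,\dots,a_M)$, where $\Phi$ is composed of $w'$ and $\theta$ and maps the constraints of $\cA$ into those of $\cJ$. Applying $\Phi$ to closed walks and to solutions shows three things: $\cJ$ is cycle-consistent; it has a solution; and a set of constraints that has solutions through all values in $\cA$ has them in $\cJ$.

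Suppose that a connected set of constraints is linked in $\cA$. Change the $a_j$ one at a time to a fixed value $a$, while the other arguments return to themselves by cycle-consistency. This connects $\Phi_i(a_1,\dots,a_M)$ to $\Phi_i(a,\dots,a)=\theta_i(a,\dots,a)$. So the set is linked in $\cJ$, and $\cJ$ is irreducible.

Each domain of $\cJ$ contains a constant map. By Theorem~\ref{thm:zhuk}, for each $i$ there is a solution of $\cJ$ that is constant at $i$. The composition of these solutions is constant at every variable and preserves the non-empty constraints of $\cB$. Its values form a solution of $\cB$.
\end{proof}

\subsection{Systems}
A \emph{system} consists of a finite set $X$, finitely many \emph{slots} and finitely many \emph{constraints}. A slot $i$ has a set $t_i\subseteq X$ of size at most $k$ and a \emph{domain} $D_i$ of types on $t_i$. A constraint consists of two distinct slots $i,j$ and a set $c\subseteq t_i\cap t_j$. A \emph{solution} is a weak order on $X$ together with types $s_i\in D_i$ that induce this order, such that $s_i$ and $s_j$ agree on $c$ for every constraint. Forgetting the order on $X$ turns a system into an instance whose variables are the slots.

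An input of $\CSP(\bC)$ gives a system with one slot for each set of at most $k$ variables. Its domains consist of the types satisfying the input there, and any two slots must agree on their intersection. By gluing, this system has a solution if and only if the input does.

A domain is \emph{basic} if it is a singleton, the set of all types, or the set of types satisfying $x\leq y$ or an atomic formula of $\bC$. A set of types is \emph{admissible} if it is the set of values taken at some slot by the solutions of a system with basic domains. There are only finitely many admissible sets up to renaming. Substituting systems into systems shows that admissible domains yield nothing new. In particular, admissible sets are closed under intersection, and under imposing $x\leq y$, $x<y$ or $x=y$; use a two-element slot that occurs in no constraint.

\begin{lemma}\label{lem:closed}
Admissible sets are closed under $L$ and $h$. There is an idempotent, shift-invariant, cyclic aligned operation $w^+$ that preserves, in every admissible set, the types with any given linear order.
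\end{lemma}
\begin{proof}
Basic domains are closed under $L$ and $h$. These can be applied slot by slot to two solutions, since Proposition~\ref{prop:order} prescribes the order of the result. An initial segment of one slot extends to an initial segment of $X$. This proves the first claim.

With indices modulo $p$, put $a_i^*=L(a_i,L(a_{i+1},\dots,L(a_{i+p-2},a_{i+p-1})\dots))$. For types $a_1,\dots,a_p$ on $Y$ with the same linear order, let $\sigma_0$ be the lexicographic order on $Y\times[p]$, and put
\[
b_i=\mu(a_i^*,\dots,a^*_{i+p-1};\sigma_0),\qquad w^+(a_1,\dots,a_p)=w(b_1,\dots,b_p).
\]
This operation is idempotent, shift-invariant and cyclic.

Suppose that the $a_i$ are the values at a slot, with set $Y$, of $p$ solutions of a system with basic domains. Applying $*$ gives $p$ solutions whose orders have the same classes. After identifying the points in each class, these orders are linear. Choose a shuffle of them in which the $p$ copies of each point of $Y$ are consecutive. For each $i$, rearrange those copies in the order $i,i+1,\dots,i+p-1$, and apply $\mu$ in every slot to the solutions taken in this order. We obtain $p$ solutions with the values $b_1,\dots,b_p$ on $Y$. By Lemma~\ref{lem:min} they all have the same linear order. Applying $w$ in every slot gives a solution with the value $w^+(a_1,\dots,a_p)$.
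\end{proof}

We shall solve all systems with admissible domains that come with a distinguished set $K\subseteq X$. We require that $K$ be contained in every slot and in the set $c$ of every constraint, and that all types in all domains induce the same linear order on $K$. Initially $K=\emptyset$. Points in no slot are discarded. The \emph{rank} of the system is the pair
\[
\big(\max\nolimits_i|t_i\setminus K|,\ \max\nolimits_i|D_i|\big),
\]
ordered lexicographically. There are boundedly many ranks. So it suffices to give a polynomial-time algorithm that may call itself on systems of smaller rank and no larger size.

\subsection{Stable families}
A set of constraints, together with the slots occurring in it, is a \emph{subsystem}. We \emph{test} the following subsystems.
\begin{enumerate}[label=(T\arabic*)]
\item For each $v\in X\setminus K$, the set of constraints with $v\in c$.
\item Form a graph whose nodes are the pairs $(i,\sigma)$, where $\sigma$ is a partition of $D_i$ into at least two admissible classes. A constraint $(i,j,c)$ joins $(i,\sigma)$ to $(j,\sigma')$ if there is a bijection between their classes such that any two types agreeing on $c$ lie in corresponding classes. For each connected component, we test the set of constraints occurring in it.
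\end{enumerate}
There are polynomially many of these. Recursion decides whether a tested subsystem, with its domains shrunk to admissible subsets, has a solution through a given value. For (T1), branch on the position of $v$ relative to $K$, and either add $v$ to $K$ or identify it with a point of $K$. This lowers the first entry of the rank. For (T2), the given value confines each slot to one class, which lowers the second entry without raising the first.

A family of non-empty sets $E_i\subseteq D_i$ is \emph{stable} if the following hold for every slot $i$ and every $a\in E_i$.
\begin{enumerate}[label=(S\arabic*)]
\item Every tested subsystem containing $i$ has a solution within $E$ taking the value $a$ at $i$.
\item For each slot $j$ there is a non-empty set $G_j$ of pairs $(b,\preceq)$, where $b\in E_j$ and $\preceq$ is a weak order on $t_i\cup t_j$ inducing the orders of $a$ and $b$, with $b=a$ if $j=i$. For every constraint between $j$ and $j'$ with set $c$, each pair in $G_j$ agrees with some pair in $G_{j'}$ in its type on $c$ and its order on $t_i\cup c$.
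\end{enumerate}
By (S2), the instance restricted to a stable family is cycle-consistent. Every solution gives a stable family of singletons, and unions of stable families are stable.

Given admissible $E_i$, the values satisfying (S1) are found by recursion and form an admissible set. Those satisfying (S2) are found by arc consistency. They also form an admissible set. To see this, unfold the constraints from each slot into a tree of sufficient depth, taking fresh copies of the points outside $t_i\cup c$ at each step, and require all copies of the slot $i$ to agree. Weak orders can be amalgamated along these trees, so the solutions of the unfolded system give exactly the surviving values.

By repeated deletion we can therefore compute the greatest stable family inside any admissible family, or find that there is none. It is again admissible.

\subsection{Free points and traps}
Let $P$ be a sequence of distinct points of $X$. A type \emph{starts with $P$} if its points from $P$ come strictly before all others and increase strictly in the order of $P$. Suppose that some stable family consists of types starting with $P$.

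For $S\subseteq X\setminus P$, call $u\in S$ \emph{free in $S$} if there is a stable family of types that start with $P$ and satisfy $u<y$ for all $y\in S\setminus\{u\}$, whenever both points are in the slot. A \emph{trap} is a non-empty set with no free point. Traps have at least two points. A point that is free in $S$ is free in every subset containing it. Hence repeatedly removing free points from a set decides whether it contains a trap. Repeating this with single points deleted, we find an inclusion-minimal trap in polynomial time.

\begin{lemma}\label{lem:free}
Let $s$ be a solution, let $S\subseteq X\setminus P$, and let $F$ be the set of $s$-least points of $S$. If $u$ is free in $F$, then it is free in $S$. In particular, all points of a minimal trap are equal in every solution.
\end{lemma}
\begin{proof}
Take a stable family witnessing that $u$ is free in $F$, and apply the map
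\[
a\mapsto h\big(a,L(s_i,a);P\cap t_i\big)
\]
at each slot $i$. The images lie in $D_i$ by Lemma~\ref{lem:closed}, and types agreeing on a constraint have images agreeing on it. The new order lists the points of $P$ first, in their given order, and then the others according to $\lex(s,a)$. The same recipe transforms a weak order on any subset of $X$, compatibly with restriction. Applying it to the weak orders in (S1) and (S2) shows that the images form a stable family. In this family $u$ precedes $S\setminus F$ because of $s$, and it precedes $F\setminus\{u\}$ because it did so before.

If $S$ is a minimal trap and $F\neq S$, then $F$ has a free point, which is then free in $S$. This is impossible.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:algorithm}}
The algorithm has three steps.

\smallskip\noindent\emph{Step 1.} Replace the domains by the greatest stable family, and recompute the tested subsystems. Repeat until nothing changes. Reject if there is no stable family. The tested subsystems now stay fixed until the next restart.

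\smallskip\noindent\emph{Step 2.} Start with the empty sequence $P$. As long as $P$ does not exhaust $X$, do the following.
\begin{enumerate}[label=(\alph*)]
\item If $X\setminus P$ contains a trap, find a minimal one. Identify its points, keep only the types in which they are equal, and restart from Step 1.
\item Otherwise, if some $u\notin K$ is free in $X\setminus P$, append it to $P$.
\item Otherwise the only free point of $X\setminus P$ is the least point $v$ of $K\setminus P$. Delete from the domains all types that violate $v\leq y$ for some $y\notin P$. If anything was deleted, restart from Step 1. If not, append $v$ to $P$.
\end{enumerate}

\noindent\emph{Step 3.} Now $P$ is a linear order $\omega=(v_1,\dots,v_n)$ of $X$. Put $P_j=(v_1,\dots,v_j)$, and let $E^j$ be the greatest stable family of types starting with $P_j$. Thus $D=E^0\supseteq E^1\supseteq\dots\supseteq E^n$, and all types in $E^n$ have order $\omega$. Accept if and only if the instance restricted to $E^n$ has a solution.

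\smallskip
Each restart removes a point or a value, so there are polynomially many. The instance in Step 3 is over a fixed finite template preserved by $w^+$, so it is solved in polynomial time by~\cite{Bulatov,Zhuk}. Any solution of it, together with $\omega$, solves the system.

Steps 1 and 2 lose no solution. For (a) this is Lemma~\ref{lem:free}. For (c), let $F$ be the set of least points of $X\setminus P$ in a solution. It is not a trap, so it contains a free point, which by Lemma~\ref{lem:free} must be $v$. Note also that points of $K$ are appended only in (c), so at Step 3 we have:
\begin{equation}\label{eq:gap}
\text{if $v\in K$ precedes $y$ in $\omega$, then $v\leq y$ in all types of the domains that involve $y$.}
\end{equation}

It remains to show that if the system has a solution, then so does the instance in Step 3. We apply Lemma~\ref{lem:transfer}. A \emph{marked type of level $j$} at slot $i$ is a pair $(a,U)$ with $a\in E^j_i$ and $U=(P_j\cap t_i)\setminus K$. The values of $\cA$ are the marked types of all levels, where one pair may have several levels. A constraint of $\cA$ requires the types and the marks to agree on $c$. The values of $\cB$ are those of level $n$, so $\cB$ is the instance of Step 3. The instance $\cA$ is cycle-consistent because each level is, and it has a solution at level $0$.

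\smallskip\noindent\emph{The instance $\cA$ is irreducible.} Consider a connected set $\Theta$ of constraints. If it lies in a tested subsystem, then (S1), applied at each level, gives solutions through all values. Suppose it does not. We show that it is linked.

By (T1), each $v\notin K$ is missing from the set $c$ of some constraint in $\Theta$. Let $a\in E_i^j$ with $j\geq1$. If $v_j\in K$, the marks of levels $j$ and $j-1$ coincide. Otherwise, walk at level $j$ from $a$ across a constraint with $v_j\notin c$. This constraint does not see the mark on $v_j$, so we can walk back through the same types at level $j-1$. Hence every marked type is connected to its version of level $0$.

Now partition each $D_i$ according to connection by closed walks in $\Theta$. By cycle-consistency, the class of $a$ is the set of values reached from $a$ along one suitable closed walk. It is therefore admissible, being defined by a path-shaped system. The constraints of $\Theta$ match these classes bijectively. If there were two or more classes, $\Theta$ would lie in a subsystem from (T2). So $\Theta$ is linked.

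\smallskip\noindent\emph{The product.} Let $(a,U)$ and $(b,U')$ be marked types at a slot $i$, one of them of level $n$. Put $a'=L(a,b)$ and $b'=L(b,a)$. These are injective types in $D_i$. For $m\leq n$ put
\[
U_m=(U\cap P_m)\cup\{y\in t_i : y\leq v\text{ in $a'$ for some }v\in K\cap P_m\},
\]
and define $U'_m$ in the same way from $U'$ and $b'$. If $(a,U)$ has level $j$, then $a'$ starts with $P_j$. So $U_m$ is an initial segment of $a'$, equal to $P_m\cap t_i$ for $m\leq j$. By~\eqref{eq:gap} and injectivity, $U_m\subseteq P_m$ for all $m$. The same holds for $U'_m$.

Start with $z=a'$. For $m=n,\dots,1$, replace $z$ first by $h(a',z;U_m)$ and then by $h(b',z;U'_m)$. The final $z$ is the product, and it lies in $D_i$. At stage $m$ the factor of level $n$ moves $P_m\cap t_i$ to the front, and no point outside $P_m$ is moved from then on. So $z$ has order $\omega$.

The set $c$ of every constraint contains $K$. Hence the restriction of $z$ to $c$ depends only on the restrictions of the two marked types to $c$, and the product preserves the constraints.

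Finally, for each $j$ the products of $E^n$ with $E^j$, in either order, form a stable family. Indeed, multiply the witnesses for (S1) and (S2) of the two factors, and use restrictions of $\omega$ as the weak orders. So all products lie in $E^n$. Lemma~\ref{lem:transfer} now shows that $\cB$ has a solution. \qed

\section{Examples}

Over the ordered random graph, let $R_\epsilon(x,y_1,y_2,y_3)$, for $\epsilon\in\{0,1\}$, say that the four points are distinct, and that if $x$ is the least of them, then the number of edges $xy_i$ is congruent to $\epsilon$ modulo $2$. The structure with relations $<$, $R_0$, $R_1$ expresses linear equations over the two-element field. Through $R_0\wedge R_1$ it also expresses the precedence constraint $x>\min(y_1,y_2,y_3)$ on distinct points.

Its CSP is in P, and it shows the algorithm at work. An edge matters only to its earlier end. So a variable $v$ may be placed first exactly when it has no forced predecessor and the equations on the edges at $v$ are solvable. This is the information carried by the subsystem (T1) for $v$. If parity is replaced by the condition that the three pairs are neither all edges nor all non-edges, the problem becomes NP-complete.

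Every finite-domain CSP also occurs in Theorem~\ref{thm:main}, up to polynomial-time equivalence. Use the elements of the finite template as colours of ordered pairs, and replace each relation $R$ by the relation saying that the colours of $(p,x_1),\dots,(p,x_\ell)$ form a tuple of $R$. So the use of the finite-domain dichotomy in our proof cannot be avoided.

\section{Outlook}

The following extensions seem natural.
\begin{itemize}
\item \emph{Vertex labels.} Without transitivity, the order of the output of a polymorphism may depend on the labels, and a tractable core that is not temporal need not have an injective binary polymorphism. Proposition~\ref{prop:order} then needs a replacement.
\item \emph{Orders on tuples, and trees.} The algorithm uses only the operations $L$, $h$, $\mu$ and $w$, and Lemma~\ref{lem:transfer} does not mention an order at all. One may ask for analogous operations when the order lives on pairs, or is replaced by the leaves of a tree.
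\item \emph{Running time.} The exponent of our algorithm depends on the number of types. We do not know whether it can be bounded in terms of $k$ alone.
\end{itemize}

\end{document}
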